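\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}\newcommand{\cZ}{\mathcal Z}\newcommand{\cD}{\mathcal D}
\newcommand{\ri}{\mathrm i}\newcommand{\OO}{\mathrm O}
\newcommand{\up}{\uparrow}\newcommand{\dn}{\downarrow}

\title{Non-Gaussian Universality of Critical Discrete $\beta$-Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider lattice log-gases on the circle with $\beta=2$ and one particle per site on average. The lattice is then expected to be a marginal perturbation of the continuous gas. We show that the central limit theorem for linear statistics fails, and that a universal one-parameter family of non-Gaussian laws takes its place. Under these laws the Schur functions of the Fourier modes are orthogonal, with squared norm $m^{d(\lambda)}$, where $d(\lambda)$ is the side of the Durfee square. No exact solvability is assumed: we allow arbitrary on-site weights of small activity, and arbitrary pair corrections with inverse square decay. Examples include a direct discretization of the circular unitary ensemble, and the critical discrete Gaussian chain with a strong nearest neighbor coupling. The proof combines confluent Cauchy determinants with a fermionic multiscale analysis.
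\end{abstract}

\tableofcontents

\section{Introduction}

The strong Szeg\H{o} theorem can be read as a central limit theorem for the eigenvalues of a Haar unitary matrix. In the form given by Diaconis and Shahshahani \cite{DS}, the traces $p_k$ of its powers converge to independent complex Gaussians of variance $k$. Equivalently, the Schur functions $s_\lambda(p_1,p_2,\dots)$ become orthonormal. Johansson \cite{Jo} showed that Gaussian fluctuations of this kind hold for continuous $\beta$-ensembles with general one-cut potentials.

It is natural to ask how much of this universality survives when the particles are put on a lattice. For the discrete $\beta$-ensembles of Borodin, Gorin and Guionnet \cite{BGG}, the global covariance is that of the continuous model. Guionnet and Huang \cite{GH} proved rigidity for these ensembles, and for $\beta\geq1$ they obtained the Tracy--Widom laws at the edge. Borot, Gorin and Guionnet \cite{BoGG} extended the global theory to several groups of particles. These works rest on Nekrasov's equations, which require the interaction to be a particular ratio of Gamma functions.

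For other discretizations the lattice may remain visible. In the Coulomb gas on roots of unity, studied by Gaudin \cite{Ga}, physical arguments predict a transition at $\beta=2q^2$ when the density is $p/q$ in lowest terms \cite{SFMP,SMP}. Below this value the fluctuations should be those of the continuous gas, and above it the gas should crystallize. The critical point is believed to be described by the marginal boundary sine-Gordon model \cite{Sc}. That model was related to free fermions in \cite{GHM,PT} and solved by current algebra in \cite{CKLM}. These works predict a whole line of fixed points, almost all of them non-Gaussian.

The closest rigorous results concern the two sides of the transition. For the discrete Gaussian chain with inverse square interaction, Fr\"ohlich and Zegarlinski \cite{FZ} proved localization at low temperature, and Garban \cite{Gar} proved a Gaussian limit at high temperature. Kjaer and Hilhorst \cite{KH} computed the covariance at a self-dual point. Lacoin, Rhodes and Vargas \cite{LRV} constructed the boundary sine-Gordon model in the whole range below the marginal value.

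In this paper we work at the critical point, with $q=1$ and $\beta=2$. We identify the joint limit law of all Fourier modes. The microscopic details of the model enter it only through one number, the variance of the first mode.

The proof has three steps. We first write the weight of a configuration as a fermionic Gaussian integral, in which linear sources generate the Schur functions. The use of fermions at this point goes back to \cite{GHM,PT}. We then integrate the fermions scale by scale, with the tree bounds of \cite{GK,Le}. Only a $2\times2$ matrix of couplings fails to contract, and we absorb it into the Gaussian measure by a counterterm, a device used for interacting dimers in \cite{GMT}. At the macroscopic scale the generating function is therefore Gaussian in the sources, and Giambelli's formula turns this into the Durfee square law.

Our result falls short of a full description of the transition. It requires small activity, and it does not treat $q\geq2$, $\beta\neq2$ or local statistics. We also do not prove that the variance of the first mode converges, so the convergence in law is stated along subsequences.

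\emph{Conventions.} Constants $C$ may change from line to line. They never depend on $L$ or on the activity $\tau$. A subscript indicates further dependence. We write $(i_1,\dots,i_d|j_1,\dots,j_d)$ for the Frobenius coordinates of a partition $\lambda$, and $d(\lambda)=d$.

\subsection{Background on Critical Discrete Ensembles}

Let $\Lambda=\bZ/L\bZ$, let $|x|$ be the distance from $x$ to $0$ in $\Lambda$, and set
\[
z_x=e^{2\pi\ri x/L},\qquad D(u)=\frac L\pi\Big|\sin\frac{\pi u}L\Big| .
\]
A configuration is a vector $e\in\bZ^\Lambda$ with $\sum_xe_x=0$. We call $e_x$ the charge at $x$, and think of it as the number of particles there minus one. We study the distributions
\begin{equation}\label{e:model}
\bP_L(e)=\frac1{Z_L}\prod_{x<y}D(x-y)^{2e_xe_y}\exp\big(-U_{x-y}(e_x,e_y)\big)\prod_x\zeta(e_x).
\end{equation}
The functions $\zeta$ and $U$ may depend on $L$.

\begin{assumption}\label{a:main}
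There are $\tau,A>0$ such that:
\begin{enumerate}
\item $\zeta(0)=1$, and $0\leq\zeta(e)\leq\tau^{e^2}$ for all $e\in\bZ$;
\item $U$ is real, $U_r(e,e')=U_{-r}(e',e)$, and $|U_r(e,e')|\leq A|e||e'||r|^{-2}$ for $r\in\Lambda\setminus\{0\}$.
\end{enumerate}
\end{assumption}

No symmetry under reflection or under $e\mapsto-e$ is required. The Fourier modes of the configuration are
\[
p_k=\sum_xe_xz_x^k,\qquad k\geq1 .
\]
We denote by $s_\lambda$ the Schur function, written as a polynomial in the power sums and evaluated at $p_1,p_2,\dots$. The products $s_\lambda\bar s_\mu$ span all polynomials in the $p_k$ and $\bar p_k$.

\subsection{Main Results}

\begin{theorem}\label{t:main}
For every $A$ there is $\tau_0>0$ such that the following holds under Assumption \ref{a:main} with $\tau\leq\tau_0$. Let $m_L=\bE|p_1|^2$. For all partitions $\lambda,\mu$,
\begin{equation}\label{e:main}
\bE\big[s_\lambda\bar s_\mu\big]=\mathbf 1_{\lambda=\mu}\,m_L^{d(\lambda)}+\OO_{A,\lambda,\mu}(L^{-1/4}).
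\end{equation}
Moreover,
\begin{equation}\label{e:mL}
m_L=4\pi^2\zeta(1)\zeta(-1)+\OO_A(\tau^3+L^{-1/4}).
\end{equation}
\end{theorem}

The value $m=1$ in \eqref{e:main} is the Szeg\H{o} limit, and $m=0$ means that there are no macroscopic fluctuations. Decreasing $\tau_0$, we may assume $\limsup m_L\leq1/2$. If $\zeta(1)\zeta(-1)\geq c\tau^2$, and $\tau$ is small in terms of $c$ and $A$, then also $\liminf m_L>0$.

For a real trigonometric polynomial $f=\sum_kf_kz^k$, let $s_\lambda[f]$ be the Schur function with power sums $kf_k$, and let $H_f=(f_{i+j+1})_{i,j\geq0}$.

\begin{corollary}\label{c:law}
Along any subsequence on which $m_L\to m$, the sequence $(p_k)_{k\geq1}$ converges in distribution, with all moments, to a law which depends only on $m$. The limit $Y(f)$ of $\sum_xe_xf(z_x)$ satisfies
\begin{equation}\label{e:laplace}
\bE\,e^{Y(f)}=\sum_\lambda m^{d(\lambda)}\,|s_\lambda[f]|^2 .
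\end{equation}
Its second and fourth cumulants are
\begin{equation}\label{e:cum}
2m\sum_{k\geq1}k|f_k|^2,\qquad 12\,m(1-m)\operatorname{tr}\big[(H_fH_f^*)^2\big].
\end{equation}
In particular, if $m>0$, then $Y(f)$ is not Gaussian for any nonconstant $f$.
\end{corollary}

For $f=t(z+\bar z)$, the right side of \eqref{e:laplace} is $e^{t^2}$ times the mean of $m^{d(\lambda)}$ under the Poissonized Plancherel measure with parameter $t^2$.

\section{Fermionic Representation}

We assume for now that $\zeta$ has finite support. All bounds will be uniform in the support, and the assumption is removed in Section \ref{s:univ}.

\subsection{Grassmann Integrals}

Take anticommuting generators $\psi_X,\bar\psi_X$ and a matrix $\mathsf C$. The Gaussian expectation $\langle\cdot\rangle_{\mathsf C}$ is the linear functional with
\[
\langle\bar\psi_{X_1}\psi_{Y_1}\cdots\bar\psi_{X_n}\psi_{Y_n}\rangle_{\mathsf C}=\det\mathsf C(X_l,Y_{l'}),
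\]
which vanishes on monomials with unequal numbers of $\psi$ and $\bar\psi$. A field with covariance $\mathsf C+\mathsf C'$ is the sum of independent fields with covariances $\mathsf C$ and $\mathsf C'$. We say that $\mathsf C$ has Gram constant $\gamma$ if $\mathsf C(X,Y)=(f_X,g_Y)$ for vectors of norm at most $\gamma$ in a Hilbert space. A matrix of operator norm at most $\gamma^2$ has this property.

Our fields carry a site $x$ and a bounded or summable internal index. They are extended to $x\in\bZ$ with a change of sign under $x\mapsto x+L$, so momenta lie in $\frac{2\pi}L(\bZ+\frac12)$.

A polynomial $V$ is \emph{admissible} if it is translation invariant, has no constant term, and each of its monomials contains equally many $\psi$ and $\bar\psi$. Write it as $V=\sum_n\sum_Xv_n(X)\Psi_{X_1}\cdots\Psi_{X_n}$, with $v_n$ antisymmetric and $\Psi$ standing for $\psi$ or $\bar\psi$. For $\ell\geq1$ and $\rho>0$ we set $w_\ell(r)=(1+r/\ell)^{1/2}$ and
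\[
N_{\ell,\rho}(V)=\frac1L\sum_{n\geq2}\rho^n\sum_X|v_n(X)|\,w_\ell(\operatorname{diam}X).
\]
Here $\operatorname{diam}X$ is the largest distance in $\Lambda$ between the sites of $X$. The following standard estimate is proved in Appendix \ref{a:step}.

\begin{lemma}\label{l:step}
Let $\mathsf C$ be translation invariant with Gram constant $\gamma$. Suppose that $\sum_x\max|\mathsf C(x)|\,w_\ell(|x|)\leq\alpha$, the maximum being over internal indices. If $V$ is admissible and $\alpha N_{\ell,\rho+4\gamma}(V)\leq\gamma^2/2$, then
\[
\big\langle e^{V(\psi+\varphi)}\big\rangle_{\mathsf C}=\mathrm{const}\cdot e^{W'(\varphi)+W''(\varphi)} .
\]
The constant is nonzero, $W'$ is $\langle V(\psi+\varphi)\rangle_{\mathsf C}$ without its constant term, $W''$ is admissible, and
\[
N_{\ell,\rho}(W')\leq N_{\ell,\rho+\gamma}(V),\qquad N_{\ell,\rho}(W'')\leq\alpha\gamma^{-2}N_{\ell,\rho+4\gamma}(V)^2 .
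\]
\end{lemma}

\subsection{Schur Functions and Sources}

Let
\[
c(u)=\frac{\pi}{L\sin(\pi u/L)},\qquad \cD^a=\frac{16^{-a}}{a!}\,\partial^a .
\]
We use generators $\psi^a_{x\sigma},\bar\psi^a_{x\sigma}$, with $x\in\Lambda$, $a\geq0$ and $\sigma\in\{\up,\dn\}$, and covariance
\begin{equation}\label{e:cov}
\langle\bar\psi^a_{x\sigma}\psi^b_{y\sigma'}\rangle=\mathbf 1_{\sigma=\sigma'}\,\cD_x^a\cD_y^b\,c(x-y),\qquad x\neq y .
\end{equation}
We set $\cJ^0_x=1$ and, for $e\geq1$,
\[
\cJ_x^{e}=16^{e(e-1)}\prod_{a<e}\psi^a_{x\up}\bar\psi^a_{x\dn},\qquad
\cJ_x^{-e}=16^{e(e-1)}\prod_{a<e}\psi^a_{x\dn}\bar\psi^a_{x\up}.
\]
No two fields of one $\cJ_x^e$ can be paired. Hence the values of the covariance at $x=y$ do not affect $\langle\prod_x\cJ^{e_x}_x\rangle$, provided that they are diagonal in $\sigma$. We fix them in Section \ref{s:short}.

Fix an integer $K\geq1$, and take further Grassmann generators $\xi_i,\bar\xi_i,\eta_i,\bar\eta_i$, $0\leq i<K$. For real $u$ let $E_i(u)=L^{-1/2}e^{2\pi\ri(i+1/2)u/L}$. The sources are
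\[
\varphi_\up=\sum_i\xi_iE_i,\qquad\bar\varphi_\up=\sum_j\bar\xi_jE_j,\qquad
\bar\varphi_\dn=\sum_i\bar\eta_i\overline{E_i},\qquad\varphi_\dn=\sum_j\eta_j\overline{E_j},
\]
with $\varphi^a_{x\sigma}=\cD^a\varphi_\sigma(x)$ and $\bar\varphi^a_{x\sigma}=\cD^a\bar\varphi_\sigma(x)$.

\begin{lemma}\label{l:rep}
If $\sum_xe_x=0$, then
\begin{equation}\label{e:rep}
\Big\langle\prod_x\cJ_x^{e_x}(\psi+\varphi)\Big\rangle=\prod_{x<y}D(x-y)^{2e_xe_y}\;\exp S,
\end{equation}
where
\[
S=\frac1{2\pi\ri}\sum_{i,j<K}(-1)^j\Big(\xi_i\bar\xi_j\,s_{(i|j)}-\bar\eta_i\eta_j\,\bar s_{(i|j)}\Big).
\]
If $\sum_xe_x\neq0$, the left side of \eqref{e:rep} contains no monomial with equally many $\xi$ and $\bar\xi$.
\end{lemma}

\begin{proof}
The last statement follows by counting the fields of spin $\up$.

For the first, consider unit positive charges at real points $u_1,\dots,u_n$ and unit negative charges at $v_1,\dots,v_n$, all distinct modulo $L$. Let $\mathsf C=(c(u_l-v_{l'}))$. Since $c$ is odd, $\langle\psi(u)\bar\psi(v)\rangle=\langle\bar\psi(u)\psi(v)\rangle=c(u-v)$. The expectation factorizes over the two spins. By Jacobi's formula for the minors of an inverse matrix, it equals
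\begin{equation}\label{e:jacobi}
(\det\mathsf C)^2\exp\sum_{l,l'}(\mathsf C^{-1})_{l'l}\Big(\varphi_\up(u_l)\bar\varphi_\up(v_{l'})+\bar\varphi_\dn(u_l)\varphi_\dn(v_{l'})\Big).
\end{equation}
Cauchy's formula identifies $(\det\mathsf C)^2$ with the product in \eqref{e:rep}.

Put $\mathsf z_l=e^{2\pi\ri u_l/L}$, $\mathsf w_l=e^{2\pi\ri v_l/L}$ and $\Gamma_{ll'}=(\mathsf z_l-\mathsf w_{l'})^{-1}$. Then $\mathsf C_{ll'}=\frac{2\pi\ri}L\mathsf z_l^{1/2}\Gamma_{ll'}\mathsf w_{l'}^{1/2}$. Border $\Gamma$ with a row point $a$ and a column point $b$, both outside the unit disc. Comparing Cauchy's formula with the Schur complement gives
\[
\frac1{a-b}-\sum_{l,l'}\frac{(\Gamma^{-1})_{l'l}}{(a-\mathsf w_{l'})(\mathsf z_l-b)}=\frac1{a-b}\,\frac{H(1/b)}{H(1/a)},
\qquad H(t)=\prod_l\frac{1-t\mathsf w_l}{1-t\mathsf z_l}=\exp\sum_{k\geq1}\frac{p_kt^k}k .
\]
By \cite[I.3, Example 9]{Ma}, $H(t)/H(t')=1+(t-t')\sum_{i,j}s_{(i|j)}t^i(-t')^j$. Expanding in $1/a$ and $1/b$, we find
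\[
\sum_{l,l'}\mathsf z_l^i(\Gamma^{-1})_{l'l}\mathsf w_{l'}^j=(-1)^js_{(i|j)}.
\]
This evaluates the first term in the exponent of \eqref{e:jacobi}. As $\mathsf C$ is real, the coefficients of the second term are the complex conjugates of those of the first. So the exponent is $S$.

Finally, let $|e_x|$ unit charges of the sign of $e_x$ tend to each site $x$, and divide by the squared Vandermonde determinant of each such group. The products of fields tend to $\cJ_x^{e_x}$. Since $D(u)/|u|\to1$ as $u\to0$, the right side tends to that of \eqref{e:rep}.
\end{proof}

Define, with a sum over all $e\in\bZ^\Lambda$,
\[
F(\psi)=\sum_e\prod_{x<y}e^{-U_{x-y}(e_x,e_y)}\prod_x\zeta(e_x)\cJ^{e_x}_x(\psi),\qquad\cZ(\varphi)=\langle F(\psi+\varphi)\rangle .
\]
By Lemma \ref{l:rep}, $\cZ(0)=Z_L$, and
\begin{equation}\label{e:gen}
\cZ(\varphi)/\cZ(0)\ \text{ and }\ \bE\exp S\ \text{ agree on monomials with equally many }\xi\text{ and }\bar\xi .
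\end{equation}

\subsection{Mayer Expansion}

For a $2\times2$ matrix $M$ let $Q_M=\sum_x\sum_{\sigma,\sigma'}\psi^0_{x\sigma}M_{\sigma\sigma'}\bar\psi^0_{x\sigma'}$, and let $|M|$ be the sum of the absolute values of the entries. Let $M_0$ have off-diagonal entries $(M_0)_{\up\dn}=\zeta(1)$ and $(M_0)_{\dn\up}=\zeta(-1)$, and zero diagonal.

\begin{lemma}\label{l:mayer}
We have $F=e^{V^*}$ with $V^*$ admissible. For each fixed $\rho$, and $\tau$ small in terms of $A$ and $\rho$,
\[
N_{1,\rho}(V^*-Q_{M_0})\leq C_{A,\rho}\tau^2 .
\]
\end{lemma}

\begin{proof}
View $F$ as the partition function of a gas of particles $(x,e)$, $e\neq0$, whose activities $\zeta(e)\cJ^e_x$ commute and are nilpotent. Two particles interact through $u=U_{x-y}(e,e')$ if $x\neq y$, and through $u=+\infty$ if $x=y$. Mayer's formula gives
\[
V^*=\sum_{n\geq1}\frac1{n!}\sum_{(x_l,e_l)}\phi_n\prod_{l=1}^n\zeta(e_l)\cJ^{e_l}_{x_l},
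\]
where $\phi_n$ is the sum over connected graphs on $n$ vertices of $\prod_{ll'}(e^{-u_{ll'}}-1)$.

By Assumption \ref{a:main}, $\sum_{l<l'}u_{ll'}\geq-CA\sum_le_l^2$, and the same holds for every subfamily. Under this stability condition, the tree-graph inequality of \cite{PY,Ue} states that
\[
|\phi_n|\leq\prod_le^{CAe_l^2}\sum_{T}\prod_{ll'\in T}\big(1-e^{-|u_{ll'}|}\big),
\]
with a sum over spanning trees. We have $w_1(\operatorname{diam})\leq\prod_{ll'\in T}w_1(|x_l-x_{l'}|)$. The weighted sum of one edge factor over one endpoint is at most $C_A|e_l||e_{l'}|$.

For $n\geq2$ there are $(n-2)!/\prod_l(d_l-1)!$ trees with degrees $d_l$, and $\sum_{d\geq1}|e|^d/(d-1)!\leq C^{e^2}$. Thus the $n$-th term has norm at most
\[
C_A^{n-1}\Big(\sum_{e\neq0}(C_A\tau)^{e^2}\rho^{2|e|}\Big)^n\leq(C_{A,\rho}\tau)^n .
\]
The term $n=1$ is $Q_{M_0}$, up to contributions from $|e|\geq2$ of norm $\OO_\rho(\tau^4)$.
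\end{proof}

\section{Multiscale Analysis}

The aim of this section is the following proposition.

\begin{proposition}\label{p:free}
Let $\tau\leq\tau_0(A)$. For every $K$ and all $L\geq L_0(K)$, there are numbers $t_\pm=\zeta(\pm1)+\OO_A(\tau^2)$ such that, coefficient by coefficient,
\[
\frac{\cZ(\varphi)}{\cZ(0)}=\exp\Big(t_+\sum_i\xi_i\bar\eta_i+t_-\sum_j\eta_j\bar\xi_j\Big)+\OO_{A,K}(L^{-1/4}).
\]
\end{proposition}

Fix a smooth even function $\chi$, with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. A symbol $\hat g$ defines the kernel $g(u)=L^{-1}\sum_k\hat g(k)e^{\ri ku}$, the sum being over $k\in\frac{2\pi}L(\bZ+\frac12)$. By Poisson summation, $g$ is the alternating $L$-periodization of the inverse Fourier transform of $\hat g$ on the line. This gives the kernel bounds below uniformly in $L$.

\subsection{The Lattice Scale}\label{s:short}

Let $c_0$ be the kernel with symbol $\hat c_0(k)=-\ri\pi\operatorname{sign}(k)\chi(k)$. The first step removes the derivative fields. From now on $\psi,\bar\psi$ without a superscript denote the fields with $a=0$.

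\begin{lemma}\label{l:short}
For each fixed $R$, and $\tau$ small in terms of $A$ and $R$, there is an admissible polynomial $I_0$ in $\psi,\bar\psi$ with $N_{1,R}(I_0)\leq C_{A,R}\tau^2$ such that, for $L\geq2\pi K$,
\[
\cZ(\varphi)=\mathrm{const}\cdot\big\langle e^{(Q_{M_0}+I_0)(\psi+\varphi)}\big\rangle_{c_0}.
\]
\end{lemma}

\begin{proof}
The function $c-c_0$ is the alternating periodization of
\[
\frac1u-\int_0^1\chi(k)\sin(ku)\,dk=-\frac1u\int_0^1\chi'(k)\cos(ku)\,dk .
\]
This function is holomorphic for $u\neq0$, and decays faster than any power in the strip $|\operatorname{Im}u|\leq1$. Cauchy's estimate on discs of radius $1/8$ gives, for sites $x\neq y$,
\begin{equation}\label{e:uv}
\big|\cD^a_x\cD^b_y(c-c_0)(x-y)\big|\leq C\,2^{-a-b}|x-y|^{-10}.
\end{equation}
Let $\mathsf C_*$ be the covariance with these entries for $x\neq y$, and with zero entries for $x=y$. It has bounded row and column sums, and so a bounded Gram constant. Its constant $\alpha$ for $\ell=1$ is bounded as well. The covariance $\mathsf C_*+\cD^a_x\cD_y^bc_0$ satisfies \eqref{e:cov}, and we use it to define the values at $x=y$.

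We integrate the field with covariance $\mathsf C_*$ by Lemmas \ref{l:step} and \ref{l:mayer}. The term $Q_{M_0}$ is unchanged at first order, and everything else has norm $\OO(\tau^2)$ at any fixed radius.

The remaining field and the sources contain only momenta $|k|\leq1$. On such fields $\cD^a$ acts as the lattice convolution with the kernel $\omega_a$ of symbol $16^{-a}(\ri k)^a\chi(k/2)/a!$. So the components with $a\geq1$ may be replaced by $\omega_a*\psi$ and $\omega_a*\bar\psi$. Since $\sum_a\sum_x|\omega_a(x)|w_1(|x|)\leq C$, this substitution costs only a constant factor in the radius $\rho$.
\end{proof}

\subsection{The Counterterm}

We regard $\psi_x$ as a row vector and $\bar\psi_x$ as a column vector. For $|M|\leq1/10$ define the matrix symbols
\[
\hat G=(1-\hat c_0M)^{-1}\hat c_0,\qquad\hat T=M(1-\hat c_0M)^{-1}.
\]
Completing the square gives, for every polynomial $P$,
\begin{equation}\label{e:square}
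\big\langle e^{Q_M(\psi+\varphi)}P(\psi+\varphi)\big\rangle_{c_0}=\mathrm{const}\cdot e^{\sum_x\varphi_x(T*\bar\varphi)_x}\,\big\langle P(\psi+\varphi')\big\rangle_G .
\end{equation}
Here the shifted sources are $\varphi'=\varphi(1-Mc_0)^{-1}$ and $\bar\varphi'=(1-c_0M)^{-1}\bar\varphi$. They contain the same momenta as $\varphi,\bar\varphi$, and their coefficients are $\OO(L^{-1/2})$.

On $0<|k|\leq1/2$ the symbol $\hat T$ depends only on the sign of $k$. By orthogonality of the exponentials, for $L\geq4\pi K$,
\begin{equation}\label{e:T}
\sum_x\varphi_x(T*\bar\varphi)_x=t_+\sum_i\xi_i\bar\eta_i+t_-\sum_j\eta_j\bar\xi_j,
\end{equation}
where $t_+=\hat T(0-)_{\up\dn}$ and $t_-=\hat T(0+)_{\dn\up}$. We apply \eqref{e:square} with $P=\exp(Q_{M_0-M}+I_0)$. It remains to find $M=M_0+\OO(\tau^2)$ for which the last factor in \eqref{e:square} is asymptotically independent of the sources.

\subsection{Iteration and Proof of Proposition \ref{p:free}}

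Let $B\geq16$ be a constant to be chosen, and set $\ell_j=B^j$ and $\chi_j(k)=\chi(\ell_jk)$. Let $J$ be the largest integer with $4\pi K\ell_J\leq L$. We take $L$ so large that $J\geq1$. Decompose $G=G_0+\dots+G_J$, with
\[
\hat G_0=\hat G(1-\chi_1),\qquad\hat G_j=\hat G(\chi_j-\chi_{j+1})\quad(0<j<J),\qquad\hat G_J=\hat G\chi_J .
\]
The following bounds are uniform in $|M|\leq1/10$.
\begin{enumerate}
\item The symbol $\hat G_j$ is bounded and supported on $|k|\leq1/\ell_j$, which contains $\OO(L/\ell_j)$ momenta. Its Fourier series shows that $G_j$ has Gram constant $\gamma\ell_j^{-1/2}$, with $\gamma$ independent of $B$ and $K$.
\item For $j<J$, the function $k\mapsto\hat G_j(k/\ell_j)$ is smooth, with derivatives bounded in terms of $B$. Hence $\sum_x\max|G_j(x)|w_{\ell_j}(|x|)\leq C_B$.
\item The symbol $\hat G_J$ contains $\OO(BK)$ momenta, and $L/\ell_J=\OO(BK)$. So the same sum for $j=J$ is at most $C_{B,K}$.
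\end{enumerate}
Put $R=8\gamma$, and define
\[
\|V\|_j=\ell_jN_{\ell_j,R\ell_j^{-1/2}}(V),\qquad\|V\|'_j=\ell_jN_{\ell_j,R\ell_j^{-1/2}/2}(V).
\]
Note that $\|Q_\nu\|_j=R^2|\nu|$ for every $j$. This expresses the marginality of $Q_\nu$. The next lemma shows that everything else contracts.

\begin{lemma}\label{l:flow}
There is a constant $C_1$, independent of $B$, with the following property. Let $j<J$, and let $V=Q_\nu+I$ be admissible, with $\|V\|_j$ small in terms of $B$. Set $\delta=\|I\|_j+C_B\|V\|_j^2$. Then there are a matrix $b$ and an admissible $I^+$, depending continuously on $(M,\nu,I)$, such that
\[
\big\langle e^{V(\psi+\phi)}\big\rangle_{G_j}=\mathrm{const}\cdot e^{(Q_{\nu+b}+I^+)(\phi)}
\]
for every field $\phi$ with momenta in $|k|\leq1/\ell_{j+1}$. Moreover,
\[
|b|\leq C_1\delta,\qquad\|I^+\|_{j+1}\leq C_1B^{-1/2}\delta .
\]
\end{lemma}

\begin{proof}
At first order, the integration changes $Q_\nu$ only by a constant. By Lemma \ref{l:step}, the left side is therefore a constant times $e^{Q_\nu+W}$, with $\|W\|_j'\leq\delta$.

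Consider the part of $W$ of degree $n\geq4$. Passing from $\|\cdot\|_j'$ to $\|\cdot\|_{j+1}$ decreases the weight $w$, and multiplies the remaining factors by $B(2/\sqrt B)^n\leq16/B$. We put these terms in $I^+$.

The part of degree two is $\sum_x\phi_x(v*\bar\phi)_x$, for a matrix kernel $v$ with $\sum_r|v(r)|w_{\ell_j}(|r|)\leq C\delta$. Here and below $r$ runs over $(-L/2,L/2]$. Set $b=\sum_rv(r)$, so that $|b|\leq C\delta$. Let $f$ be the kernel with symbol $\chi(\ell_{j+1}k/2)$. On the fields under consideration $f*\bar\phi=\bar\phi$, and so
\[
v*\bar\phi=b\bar\phi+\tilde v*\bar\phi,\qquad\tilde v=\sum_rv(r)\big(f(\cdot-r)-f\big).
\]
The kernel $f$ is smooth and rapidly decaying on the scale $\ell_{j+1}$. Treating $|r|\leq\ell_{j+1}$ and $|r|>\ell_{j+1}$ separately, we get
\[
\sum_x|f(x-r)-f(x)|\,w_{\ell_{j+1}}(|x|)\leq C\big(|r|/\ell_{j+1}\big)^{1/2}\leq CB^{-1/2}w_{\ell_j}(|r|).
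\]
Thus the quadratic form with kernel $\tilde v$ has $\|\cdot\|_{j+1}$ norm at most $CB^{-1/2}\delta$, and we add it to $I^+$. Continuity follows from the uniform convergence of the series in Lemma \ref{l:step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:free}]
Fix $B$ so large that $2C_1B^{-1/2}\leq\vartheta:=B^{-1/4}$. Note that $\vartheta\leq1/2$. By Lemma \ref{l:short}, $\|I_0\|_0\leq\varepsilon:=C_A\tau^2$. Consider the compact convex set
\[
\mathcal K=\big\{(\nu_0,\dots,\nu_{J-1}):\ |\nu_j|\leq4C_1\varepsilon\vartheta^j\big\}.
\]
Given a point of $\mathcal K$, put $M=M_0-\nu_0$. For $j=0,\dots,J-1$ in turn, apply Lemma \ref{l:flow} to $Q_{\nu_j}+I_j$, and call the result $(b_j,I_{j+1})$.

Suppose that $\|I_j\|_j\leq\varepsilon\vartheta^j$. Then $\|Q_{\nu_j}+I_j\|_j\leq C\varepsilon\vartheta^j$. If $\tau_0$ is small enough, independently of $K$ and $L$, this gives $\delta\leq2\varepsilon\vartheta^j$. By induction, for all $j<J$,
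\begin{equation}\label{e:decay}
\|I_{j+1}\|_{j+1}\leq\varepsilon\vartheta^{j+1},\qquad|b_j|\leq2C_1\varepsilon\vartheta^j .
\end{equation}
Hence the continuous map $(\nu_j)_j\mapsto\big(-\sum_{j\leq i<J}b_i\big)_j$ sends $\mathcal K$ into itself. By Brouwer's theorem it has a fixed point. At this point $\nu_{j+1}=\nu_j+b_j$ for all $j<J$, with $\nu_J=0$.

The field with covariance $G_{j+1}+\dots+G_J$ and the sources $\varphi'$ contain only momenta $|k|\leq1/\ell_{j+1}$. We may therefore chain the identities of Lemma \ref{l:flow}, which gives
\[
\big\langle e^{(Q_{M_0-M}+I_0)(\psi+\varphi')}\big\rangle_G=\mathrm{const}\cdot\big\langle e^{I_J(\psi+\varphi')}\big\rangle_{G_J}.
\]
By \eqref{e:decay}, $\|I_J\|_J\leq\varepsilon\ell_J^{-1/4}=\OO_{A,K}(L^{-1/4})$. So for $L\geq L_0(K)$ Lemma \ref{l:step} applies once more. The right side is a constant times $e^{W(\varphi')}$, with $\|W\|'_J=\OO_{A,K}(L^{-1/4})$.

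The part of degree $n$ of $W$ contributes to each coefficient of $W(\varphi')$ at most
\[
C_{n}\,L\cdot L^{-n/2}\cdot\ell_J^{n/2-1}\|W\|_J'=\OO_{A,K,n}(L^{-1/4}),
\]
and only $n\leq4K$ can occur. We combine this with Lemma \ref{l:short}, \eqref{e:square} and \eqref{e:T}. The constants cancel in the ratio $\cZ(\varphi)/\cZ(0)$. Finally, $M=M_0+\OO_A(\tau^2)$ and $\hat T=M+\OO(|M|^2)$, which gives the estimate on $t_\pm$.
\end{proof}

\section{Universality}\label{s:univ}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\lambda=(i_1,\dots,i_d|j_1,\dots,j_d)$ and $\mu=(i'_1,\dots,i'_{d'}|j'_1,\dots,j'_{d'})$, and take $K$ larger than all these coordinates. We compare the coefficients of
\[
\prod_{l=1}^d\xi_{i_l}\bar\xi_{j_l}\prod_{l=1}^{d'}\bar\eta_{i'_l}\eta_{j'_l}
\]
in \eqref{e:gen}. Giambelli's formula \cite[I.3, Example 9]{Ma} states that $s_\lambda=\det(s_{(i_l|j_{l'})})$. So the coefficient in $\bE\exp S$ is
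\[
(2\pi\ri)^{-d}(-2\pi\ri)^{-d'}(-1)^{\sum j_l+\sum j'_l}\;\bE[s_\lambda\bar s_\mu].
\]
In the exponential of Proposition \ref{p:free} the coefficient vanishes unless $\lambda=\mu$. In that case it is $(t_+t_-)^d$, because $\xi_i\bar\eta_i\,\eta_j\bar\xi_j=\xi_i\bar\xi_j\,\bar\eta_i\eta_j$. Therefore
\[
\bE[s_\lambda\bar s_\mu]=\mathbf 1_{\lambda=\mu}(4\pi^2t_+t_-)^{d(\lambda)}+\OO_{A,K}(L^{-1/4}).
\]
The case $\lambda=\mu=(1)$, with the same $K$, gives $m_L=4\pi^2t_+t_-+\OO_{A,K}(L^{-1/4})$. This proves \eqref{e:main} and \eqref{e:mL} for $L\geq L_0(K)$ and finitely supported $\zeta$.

Both parts of the covariance in Section \ref{s:short} have bounded Gram constants. Gram's inequality applied to \eqref{e:rep} at $\varphi=0$, together with the stability of $U$, bounds the unnormalized weight of $e$ by $(C_A\tau)^{\sum e_x^2}$. Also $Z_L\geq1$. So for fixed $L$ the measure \eqref{e:model} is well defined and has uniformly bounded moments, which covers $L<L_0(K)$. The same bound lets us remove the truncation of $\zeta$ by dominated convergence.
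\end{proof}

\begin{proof}[Proof of Corollary \ref{c:law}]
By Theorem \ref{t:main}, all joint moments of the $p_k,\bar p_k$ converge. Write $p_k^n=\sum_\lambda\chi^\lambda_{(k^n)}s_\lambda$, where the $\chi^\lambda$ are the characters of the symmetric group. Then
\[
\lim\bE|p_k|^{2n}=\sum_\lambda\big(\chi^\lambda_{(k^n)}\big)^2m^{d(\lambda)}\leq k^nn!.
\]
So the limiting moments determine a unique law, with Gaussian tails, and we have convergence in distribution.

Under this law, the Cauchy identity $\exp\sum_{k\geq1}f_kp_k=\sum_\lambda s_\lambda[f]s_\lambda$ holds in $L^2$. The variable $e^{Y(f)}$ is the squared modulus of its left side. This gives \eqref{e:laplace}.

For the cumulants, note that $s_{(i|j)}[tf]=(-1)^jtf_{i+j+1}+\OO(t^2)$. By Giambelli's formula, $s_\lambda[tf]=\OO(t^{d(\lambda)})$, and the coefficient of $t^{d(\lambda)}$ is a minor of $H_f$ up to sign. Put
\[
v=\operatorname{tr}H_fH_f^*=\sum_{k\geq1}k|f_k|^2,\qquad h=\operatorname{tr}\big[(H_fH_f^*)^2\big].
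\]
The squared moduli of the $2\times2$ minors of $H_f$ sum to $(v^2-h)/2$. Hence
\[
\sum_\lambda m^{d(\lambda)}|s_\lambda[tf]|^2=1+m\,a(t)+\tfrac12m^2(v^2-h)t^4+\OO(t^5),
\]
where $a(t)$ does not depend on $m$. At $m=1$ the left side equals $e^{vt^2}$, again by the Cauchy identity. So $a(t)=vt^2+\frac12ht^4+\OO(t^5)$, and
\[
\log\bE\,e^{tY(f)}=mvt^2+\tfrac12m(1-m)ht^4+\OO(t^5).
\]
This is \eqref{e:cum}. Since $m\leq1/2$, and $h>0$ for nonconstant $f$, the fourth cumulant is positive whenever $m>0$.
\end{proof}

\section{Examples and Generalizations}

\subsection{A Discretized Circular Unitary Ensemble}

Place $L$ labeled particles on the $L$-th roots of unity, with weight equal to the product of their squared mutual distances. Two particles on the same site are declared to be at distance $2\pi a/L$, where $a>0$ is fixed. The occupation numbers $n_x$ then have weight
\[
\prod_{x<y}|z_x-z_y|^{2n_xn_y}\prod_x\frac{(2\pi a/L)^{n_x(n_x-1)}}{n_x!}.
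\]
Put $e_x=n_x-1$. We use $\prod_{y\neq x}|z_x-z_y|=L$, $|z_x-z_y|=2\pi D(x-y)/L$ and $2\sum_{x<y}e_xe_y=-\sum_xe_x^2$. The weight becomes proportional to \eqref{e:model}, with $U=0$ and
\[
\zeta(e)=\frac{a^{e^2}}{(e+1)!}\quad(e\geq-1),\qquad\zeta(e)=0\quad(e<-1).
\]
For $1\leq k<L$, the mode $p_k$ is the sum of the $k$-th powers of the particle positions.

\begin{corollary}
For all sufficiently small $a>0$, the discretized ensemble satisfies \eqref{e:main} with $m_L=2\pi^2a^2+\OO(a^3+L^{-1/4})$. Every subsequential limit of every nonconstant trigonometric linear statistic is non-Gaussian.
\end{corollary}

The density $\prod|z_i-z_j|^2$ therefore loses its central limit theorem when it is discretized in this way. This contrasts with the Gaussian limits of \cite{BGG}.

\subsection{The Critical Discrete Gaussian Chain}

Consider height functions $h:\Lambda\to\bZ$, modulo constants, with weight
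\[
\exp\Big(-\sum_{x<y}c(x-y)^2(h_x-h_y)^2-\kappa\sum_x(h_x-h_{x-1})^2\Big).
\]
The coupling $c(r)^2$ is the periodization of $r^{-2}$. Its coefficient is the predicted critical one.

Let $\Delta$ be the discrete Laplacian. Let $\Phi$ be the even function on $\Lambda$ with $\Phi(0)=0$ and $\Delta\Phi(r)=-c(r)^2$ for $r\neq0$. With $e_x=h_x-h_{x-1}$, summation by parts turns the first sum into $-2\sum_{x<y}e_xe_y\Phi(x-y)$.

Since $(\log D)''=-c^2$, we have $\Delta(\Phi-\log D)(r)=\OO(|r|^{-4})$ for $|r|\geq2$. We sum this twice, starting from the antipodal point and using evenness. The result is
\[
\Phi(r)=\log D(r)+b_L+\OO(|r|^{-2}),\qquad r\neq0 .
\]
The constant $b_L$ is bounded, because $\Phi(1)=\frac12\sum_{r\neq0}c(r)^2$ is bounded. So the law of $e$ is \eqref{e:model}, with $\zeta(e)=\exp(-(\kappa+b_L)e^2)$, and with a constant $A$ independent of $\kappa$. Finally, $p_k=(1-e^{2\pi\ri k/L})\sum_xh_xz_x^k$.

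\begin{corollary}
For all sufficiently large $\kappa$, the chain satisfies \eqref{e:main}, and every limit point $m$ of $m_L$ lies in $(0,1)$. Along the corresponding subsequence, the height modes $L^{-1}\sum_xh_xz_x^k$ converge jointly to $\ri p_k/(2\pi k)$, where $(p_k)$ has the non-Gaussian law of Corollary \ref{c:law}.
\end{corollary}

\appendix
\section{One Integration Step and Proof of Lemma \ref{l:step}}\label{a:step}

We use the following bound of Gaw\k{e}dzki--Kupiainen and Lesniewski \cite{GK,Le}; see also \cite{GMR}. Let $\Psi(P_1),\dots,\Psi(P_n)$ be monomials in a Gaussian Grassmann field with Gram constant $\gamma$. Their joint cumulant has absolute value at most
\[
\gamma^{\sum_l|P_l|-2(n-1)}\sum_T\prod_{\{X,Y\}\in T}|\langle\Psi_X\Psi_Y\rangle| .
\]
Here $T$ runs over the sets of $n-1$ disjoint pairs of fields which join the $n$ monomials into a tree.

\begin{proof}[Proof of Lemma \ref{l:step}]
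Expand $\log\langle e^{V(\psi+\varphi)}\rangle$ in cumulants. In each monomial of $V$, choose the set $P_l$ of fields which are integrated. Each of the other fields carries a factor $\rho$ in the norm.

For the first cumulant, Gram's inequality gives a factor $\gamma$ for each integrated field. This is the bound on $W'$.

Let $n\geq2$. There are $(n-2)!/\prod_l(d_l-1)!$ labeled trees with degrees $d_l$. For each of them, the fields on the edges can be chosen in at most $\prod_l|P_l|!/(|P_l|-d_l)!$ ways. Summing over the degrees, the number of sets $T$ is at most $(n-2)!\prod_l4^{|P_l|}$.

The weight $w_\ell$ of the diameter of the union is at most the product of the weights of the $n$ monomials and of the $n-1$ edges. We sum over positions by removing the leaves of the tree one at a time. By translation invariance, each edge contributes at most $\alpha$. The sum over the sets $P_l$ replaces $\rho$ by $\rho+4\gamma$. Hence the $n$-th term of the expansion has norm at most
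\[
\frac{(n-2)!}{n!}\big(\alpha\gamma^{-2}\big)^{n-1}N_{\ell,\rho+4\gamma}(V)^n .
\]
Its constant part is at most $L$ times this quantity. Under the hypothesis the series converges, so the constant in the lemma is nonzero. Summing over $n\geq2$ gives the bound on $W''$.
\end{proof}

\end{document}
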